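\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\VEL}{VEL}
\DeclareMathOperator{\EEL}{EEL}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\mult}{mult}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\newtheorem{ques}{Question}
\theoremstyle{remark}
\newtheorem{rqe}[thm]{Remark}

\title{On the Parabolicity of Limits of Arbitrary Sphere Packings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a local limit of uniformly rooted finite sphere packings in $\R^d$ is always $d$-parabolic. This was shown by Benjamini and Curien when tangent balls have comparable radii, and by Lee when the degrees are bounded. We also answer, in every dimension, the question of Benjamini and Curien on parabolicity for edges: an integral test decides exactly which tails of the degree force it. Both results follow from almost sure lower bounds, of optimal order, on the growth of extremal length. As an application, an ergodic unimodular graph packed in $\R^d$ is either $d$-parabolic or $p$-parabolic for no $p$.
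\end{abstract}

\section{Introduction}

Benjamini and Schramm \cite{BS01} proved that local limits of finite planar graphs of bounded degree are recurrent. Benjamini and Curien \cite{BC} found the counterpart of this theorem for tangency graphs of balls in $\R^d$: the limits are $d$-parabolic, provided that the ratio of the radii of two tangent balls is uniformly bounded. This condition forces the degrees to be bounded. Lee \cite{Lee2} later showed that bounded degrees alone suffice, and that packings in $\R^d$ may be replaced by quasi-packings in an Ahlfors $d$-regular space, $d\ge2$.

When degrees are unbounded there are two notions of parabolicity, according to whether lengths are put on vertices or on edges. Both are well understood in the plane. Limits of finite planar maps are $2$-parabolic for vertices, by the work of Angel, Hutchcroft, Nachmias and Ray \cite{AHNR18}. For edges, $2$-parabolicity is recurrence. It may fail, but Gurel-Gurevich and Nachmias \cite{GN} proved that it holds if the degree of the root has an exponential tail, and Lee \cite{Lee1} obtained a sharp summability criterion when that degree has a finite second moment. For $d\ge3$ we know of no result on either notion beyond bounded degrees. The case of edges is Question~6 of \cite{BC}.

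This note settles both cases in all dimensions. For vertices, \emph{no hypothesis is needed} (Theorem~\ref{vertex}). For edges we give a necessary and sufficient condition on the tail of the degree (Theorem~\ref{edge}). For instance, a tail $\exp(-k^\alpha)$ forces $d$-parabolicity for edges if and only if $\alpha\ge 1/(d-1)$. Behind both statements is an estimate of the speed at which extremal length grows (Theorem~\ref{main}). For bounded degrees it says that the root lies in a set of at most $n$ vertices whose complement is at extremal length at least $c(\log n)^{d-1}$, as in $\Z^d$. For unbounded degrees the rate depends on their distribution, and planar examples show that it is optimal.

We use neither limiting packings nor the lemma of \cite{BS01} on supported points. Geometry enters only through a random form of the separator theorem of Miller, Teng, Thurston and Vavasis \cite{MTTV}, so the results also cover Lee's quasi-packings and graphs with an excluded minor. Two ideas are taken from \cite{Lee1,Lee2}: using one metric for each scale of \emph{volume}, and measuring the degree by its mean on small events. Lee's growth condition does not imply parabolicity when degrees are unbounded (Remark~\ref{gauged}). The additional tool is Lemma~\ref{division}, a random $\ell^p$ analogue of the divisions of Frederickson \cite{Fr}, which controls how many regions a vertex borders.

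\section{Notation and terminology}

Graphs are simple and locally finite. Finite graphs may be disconnected, and a rooted graph is identified with the component of its root. By convention an isolated vertex has degree $1$. We write $\partial W$ for the set of vertices outside $W$ having a neighbor in $W$. Throughout, $p>1$ is a real number.

\subsection{Packings and separators}

A graph is \emph{packable in $\R^d$} if it is the tangency graph of a family of balls of $\R^d$ with disjoint interiors. Nothing is assumed about the radii. By the circle packing theorem, finite planar graphs are packable in $\R^d$ for all $d\ge2$.

The following extension is from \cite{Lee2}. Let $\mathcal X$ be an Ahlfors $d$-regular metric measure space, that is, one in which balls of radius $r\le\operatorname{diam}\mathcal X$ have measure comparable to $r^d$. A graph is \emph{$(\tau,M)$-quasi-packed} in $\mathcal X$ if each vertex $v$ is given a Borel set $P_v$, of diameter $r_v$, lying between a ball with center $z_v$ and the concentric ball $\tau$ times larger, in such a way that
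\begin{itemize}
\item $\dist(P_u,P_v)\le\tau\min(r_u,r_v)$ whenever $u$ and $v$ are adjacent;
\item a closed ball of radius $r\ge0$ meets at most $M$ sets $P_v$ with $r_v\ge\tau r$.
\end{itemize}
Comparing volumes shows that a sphere packing in $\R^d$ is a $(1,M)$-quasi-packing with $M=M(d)$. We shall need a single consequence of these definitions.

\begin{defi}
Let $K\ge2$. A finite graph $(V,E)$ is \emph{$(p,K)$-separable} if for every finite measure $\mu$ on $V$ there is a random partition $V=X\sqcup T\sqcup Y$, with no edge between $X$ and $Y$, such that
$$\mu(X),\ \mu(Y)\le\Big(1-\frac1K\Big)\mu(V)\quad\text{almost surely,}\qquad\text{and}\qquad\sum_{v\in V}\P(v\in T)^p\le K .$$
\end{defi}

This is the dual form of a separator theorem with vertex costs, see \cite{St} and Section~\ref{minors}. The property passes to subgraphs and to larger values of $p$ and $K$.

\begin{pro}\label{sep}
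A finite graph packable in $\R^d$ is $(d,K)$-separable with $K=K(d)$. The same holds for finite graphs $(\tau,M)$-quasi-packed in an Ahlfors $d$-regular space $\mathcal X$, for any real $d>1$, with $K=K(\mathcal X,\tau,M)$.
\end{pro}

For balls this is essentially in \cite{MTTV}. We include a proof, which adapts that of Har-Peled \cite{HP}.

\begin{proof}
First, for every $z\in\mathcal X$ and $\rho>0$,
\begin{equation}\label{volume}
\sum_{v:\ \dist(z,P_v)\le2\rho}\min(r_v,\rho)^d\le C\rho^d .
\end{equation}
Indeed, the sets in this sum with $r_v\le\rho$ lie in $B(z,3\rho)$, have measure at least $cr_v^d$, and cover no point more than $M$ times. The others are bounded in number, since $B(z,3\rho)$ is covered by boundedly many balls of radius $\rho/\tau$.

We may assume $\mu(V)=1$. Put the mass of $v$ at $z_v$. Choose $\Lambda$ so that every ball is covered by $\Lambda$ balls of a quarter of its radius, and let $\theta=1/(2\Lambda)$. If a point $z$ has mass at least $\theta$, take $T=\{v:z_v=z\}$, which has at most $M$ elements, and $Y=\varnothing$. Otherwise the infimum $\rho_0$ of the radii of balls of mass at least $\theta$ is positive. Pick such a ball $B(z,\rho)$ with $\rho<2\rho_0$. Then $B(z,2\rho)$ has mass at most $\Lambda\theta=1/2$. Let $t$ be uniform in $[\rho,2\rho]$, put $g_v=\dist(z,P_v)$, and set
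$$X=\{v:g_v+(1+\tau)r_v<t\},\qquad Y=\{v:g_v>t\}.$$
Then $\mu(X)\le1/2$ and $\mu(Y)\le1-\theta$. A neighbor $v$ of $u\in X$ satisfies $g_v\le g_u+(1+\tau)r_u<t$, so it is not in $Y$. Finally $\P(v\in T)$ vanishes if $g_v>2\rho$ and is always at most $\min(1,(1+\tau)r_v/\rho)$. We conclude by \eqref{volume}.
\end{proof}

\subsection{Parabolicity for vertices and for edges}

The \emph{vertex $p$-extremal length} of a family $\Gamma$ of self-avoiding paths in $G=(V,E)$ is
$$\VEL_p(\Gamma)=\sup_{m:V\to\R_+}\ \inf_{\gamma\in\Gamma}\ \frac{\big(\sum_{v\in\gamma}m(v)\big)^p}{\|m\|_p^p},$$
where $0<\|m\|_p<\infty$; see \cite{HS,BS13}. The \emph{edge $p$-extremal length} $\EEL_p(\Gamma)$ is defined in the same way with $m:E\to\R_+$. A connected graph is \emph{$p$-parabolic} if the family of infinite paths from a vertex has infinite $\VEL_p$, and \emph{edge $p$-parabolic} if this family has infinite $\EEL_p$. By H\"older's inequality, $G$ is not $p$-parabolic if some random infinite path $\gamma$ from a fixed vertex satisfies
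\begin{equation}\label{randompath}
\sum_v\P(v\in\gamma)^{p/(p-1)}<\infty .
\end{equation}

To quantify parabolicity, we set
$$\VEL_p(x;n)=\sup_{W\ni x,\ |W|\le n}\VEL_p\big(\text{paths from $x$ to }V\setminus W\big),$$
and define $\EEL_p(x;n)$ likewise. One may take $W$ connected and stop paths when they leave it, so these quantities depend only on the ball of radius $n$ around $x$. They are nondecreasing in $n$. If one of them tends to infinity, the graph is parabolic in the corresponding sense.

\subsection{Limits of graphs}

Following \cite{BC}, a random finite rooted graph is \emph{unbiased} if its root is uniform given the graph. We call $(G,o)$ a \emph{limit} of graphs of a given class if there are unbiased random graphs in that class whose balls of any fixed radius around the root converge in distribution to those of $(G,o)$. Here is our first result.

\begin{thm}\label{vertex}
Let $d\ge2$. Every limit of finite graphs packable in $\R^d$ is almost surely $d$-parabolic.
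\end{thm}

The exponent cannot be lowered, as $\Z^d$ shows \cite{Ma}. For edges the degrees matter. Given an integrable random variable $D$ with values in $\{1,2,\dots\}$, let
$$\Psi(\eps)=\Psi_D(\eps)=\inf_{t\ge0}\big(t\eps+\E(D-t)^+\big),\qquad\eps\ge0 .$$
For $\eps\le1$ we have $\Psi(\eps)=\int_0^\eps D^*$, where $D^*$ is the nonincreasing function on $(0,1)$ with the law of $D$. The function $\Psi$ is continuous, concave and nondecreasing, with $\Psi(0)=0$ and $\Psi(\eps)\ge\min(\eps,1)$. In particular $\Psi(\eps)/\eps$ is nonincreasing. For $n\ge1$ put
\begin{align*}
I_p(n)&=\int_{1/n}^1a(\eps)\,\frac{d\eps}{\eps},&&\text{where }a(\eps)=\Big(\frac{\eps}{\Psi(\eps)}\Big)^{1/(p-1)},\\
L(n)&=\#\{i\ge0:\xi_i\le1\},&&\text{where }\xi_0=1/n\text{ and }\xi_{i+1}=2\Psi(\xi_i).
\end{align*}
The function $a$ is nondecreasing, is at most $1$ on $(0,1]$, and satisfies $a(2\eps)\le2^{1/(p-1)}a(\eps)$. The number $L(n)$ is finite and nondecreasing in $n$. It \emph{always} tends to infinity, because $\Psi$ is continuous at $0$.

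\begin{thm}\label{edge}
Let $p\ge d\ge2$ and let $D$ be as above. The following are equivalent.
\begin{enumerate}
\item Every limit $(G,o)$ of finite graphs packable in $\R^d$ such that $\P(\deg o>k)\le\P(D>k)$ for all large $k$ is almost surely edge $p$-parabolic.
\item $\displaystyle\int_0^1\Big(\frac{\eps}{\Psi_D(\eps)}\Big)^{1/(p-1)}\frac{d\eps}{\eps}=\infty$.
\end{enumerate}
\end{thm}

For $p=d=2$ this is the criterion of \cite{Lee1}, without the assumption on the second moment. The positive parts of both theorems are contained in the next one.

\begin{thm}\label{main}
Let $(G,o)$ be a limit of $(p,K)$-separable graphs. Then $D=\deg o$ is integrable, and there is $c=c(p,K)>0$ such that for every integer $n\ge1$
\begin{align}
\P\big(\VEL_p(o;n)\le c\,L(n)^{p-1}\big)&\le2^{1-L(n)/2},\label{vbound}\\
\P\big(\EEL_p(o;n)\le c\,I_p(n)^{p-1}\big)&\le e^{-I_p(n)/2}.\label{ebound}
\end{align}
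Consequently $\liminf_n\VEL_p(o;n)/L(n)^{p-1}\ge c$ almost surely. If $I_p(\infty)=\infty$, then also $\liminf_n\EEL_p(o;n)/I_p(n)^{p-1}\ge c$ almost surely.
\end{thm}

Together with Proposition~\ref{sep}, this gives Theorem~\ref{vertex}. It also gives the implication $2\Rightarrow1$ of Theorem~\ref{edge}, since domination of the tail for $k\ge k_0$ yields $\Psi_{\deg o}\le(k_0+1)\Psi_D$ on $[0,1]$. The converse implication and the optimality of both rates are proved in Section~\ref{optimal}.

\section{Proof of Theorem \ref{main}}

There are three steps.
\begin{enumerate}
\item We cut a finite separable graph into small random regions, controlling how often each vertex lies on their boundaries.
\item For a vertex $x$, the probability of lying on the boundary of the region of $x$ defines a metric. Adding these metrics over many scales, we show that \emph{every} large set of vertices contains one with large extremal length. The set of bad vertices is therefore small.
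\item We pass to the limit.
\end{enumerate}
In this section the constants $c,C$ depend only on $p$ and $K$, and may change from line to line.

\subsection{Random divisions}

A \emph{division} of a finite graph $(V,E)$ is a family $\mathcal R$ of disjoint subsets of $V$, called \emph{regions}, with no edge between different regions. Let $S$ be the set of vertices lying in no region, so that $\partial R\subset S$ for every region $R$. Put
$$\mult(v)=\one_{v\in S}+\#\{R\in\mathcal R:v\in\partial R\}.$$
For a random division we write $\omega(v)=\P(v\in S)$ and $h(v)=\E\mult(v)$. Clearly
\begin{equation}\label{omegah}
\omega(v)\le h(v)\le2\deg(v)\,\omega(v).
\end{equation}

\begin{lem}\label{division}
Let $(V,E)$ be $(p,K)$-separable, let $\mu$ be a probability measure on $V$, and let $N>0$. There is a random division whose regions all have mass at most $1/N$, and such that
$$\sum_{v\in V}\omega(v)^{p-1}h(v)\le CN .$$
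\end{lem}

\begin{proof}
If $N\le1$ take the single region $V$. Otherwise let $b=(1-1/K)^{-1}\in(1,2]$ and let $k$ be the least integer with $b^k\ge N$. Starting from $\mathcal R_0=\{V\}$, we build divisions $\mathcal R_i$ whose regions have mass at most $b^{-i}$. The required division will be $\mathcal R_k$.

Call $R\in\mathcal R_i$ \emph{heavy} if $\mu(R)>b^{-i-1}$. There are at most $b^{i+1}$ heavy regions. For each of them, sample a partition $(X_R,T_R,Y_R)$ of the \emph{whole} set $V$, given by separability for the restriction of $\mu$ to $R$. Replacing each heavy $R$ by $R\cap X_R$ and $R\cap Y_R$ produces $\mathcal R_{i+1}$. Let $\omega_R(v)=\P(v\in T_R\mid\mathcal R_i)$.

A vertex outside $T_R$ cannot have neighbors in both $X_R$ and $Y_R$, and a vertex of $R\setminus T_R$ borders neither of the two new regions. So the splitting of $R$ raises the multiplicity by at most $3$ on $R\cap T_R$, by at most $1$ on $\partial R\cap T_R$, and nowhere else. Define $\eta>0$ by $1+\eta=b^{1/(2p)}$. For $v\in\partial R$ we use $\omega_R(v)\le\eta+\eta^{1-p}\omega_R(v)^p$, and obtain
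$$\E\big[\mult_{i+1}(v)\mid\mathcal R_i\big]\le(1+\eta)\mult_i(v)+3\sum_{R\text{ heavy}}\one_{v\in R}\,\omega_R(v)+\eta^{1-p}\sum_{R\text{ heavy}}\omega_R(v)^p .$$
Since regions are disjoint, the first sum has $\ell^p$ norm at most $(Kb^{i+1})^{1/p}$. The second has $\ell^1$ norm at most $Kb^{i+1}$. Taking expectations gives nonnegative functions $\alpha_i,\beta_i$ with
$$h_{i+1}\le(1+\eta)h_i+\alpha_i+\beta_i,\qquad\|\alpha_i\|_p\le Cb^{i/p},\quad\|\beta_i\|_1\le Cb^i .$$
Now $h_0=0$ and $1+\eta<b^{1/p}$. Summing geometric series, we get $h_k\le\alpha+\beta$ with $\alpha,\beta\ge0$ and $\|\alpha\|_p^p+\|\beta\|_1\le Cb^k\le CN$. Finally $\omega\le\min(1,h)$, so that for $\mathcal R_k$
\[\omega^{p-1}h\le\min(h^p,h)\le(2\alpha)^p+2\beta .\qedhere\]
\end{proof}

\subsection{Extremal length in finite graphs}

Let $\Psi$, $L$ and $I_p$ be attached to some integrable $D$, and fix $n$. For a finite graph $H$, we write $\Psi_H$ for the function attached to the degree of a uniform vertex.

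\begin{pro}\label{finite}
Let $H=(V,E)$ be $(p,K)$-separable and assume $\Psi_H(\eps)\le2\Psi(\eps)$ for $\eps\ge1/n$. Then \eqref{vbound} and \eqref{ebound} hold for a uniform vertex $o$ of $H$.
\end{pro}

\begin{proof}
Write $\av f=|V|^{-1}\sum_vf(v)$. If $0\le f\le1$, then $f\deg\le tf+(\deg-t)^+$ for all $t\ge0$, so $\av{f\deg}\le\Psi_H(\av f)$.

Let $A\subset V$ have $\delta|V|$ elements. Let $\eps_0,\dots,\eps_{J-1}$ be scales, to be chosen below, with $2^l/n\le\eps_l\le\delta$. For each $l$ apply Lemma~\ref{division} with $N=8\eps_l|V|$, taking for $\mu$ the average of the uniform probabilities on $V$ and on $A$. This gives $\mathcal R_l,S_l,\omega_l,h_l$, with
\begin{equation}\label{moments}
\av{\omega_l^p}\le\av{\omega_l^{p-1}h_l}\le C\eps_l,\qquad\text{and hence}\qquad\av{\omega_l^p\deg}\le C\Psi(\eps_l).
\end{equation}
Let $R_l(x)$ be the region containing $x$, or $\{x\}$ if $x\in S_l$. These sets form a partition of $V$, and the choice of $\mu$ and $N$ gives
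\begin{equation}\label{sizes}
|R_l(x)\setminus\{x\}|\le\frac1{4\eps_l},\qquad|R_l(x)\cap A|\le\frac\delta{\eps_l}.
\end{equation}
Define the deterministic set
$$W(x)=\big\{y:\P(y\in R_l(x))>1/2\text{ for some }l\big\}.$$
It contains $x$ and, by \eqref{sizes}, at most $\sum_l1/(2\eps_l)<n$ other vertices. Thus $|W(x)|\le n$. For each $l$, a given path from $x$ to $V\setminus W(x)$ leaves $R_l(x)$ with probability at least $1/2$. We shall combine the scales through the convexity inequality
\begin{equation}\label{convex}
\Big(\sum_lu_l\Big)^p\le p\sum_l(u_0+\dots+u_l)^{p-1}u_l\qquad(u_l\ge0).
\end{equation}

\medskip\noindent\emph{Vertices.}
Write $L=L(n)$ and suppose $\delta\ge\xi_{\lfloor L/2\rfloor}$. Fix an integer $s$ with $(s-1)(p-1)\ge1$. We take $\eps_l=\xi_{sl}$ for $0\le sl\le\lfloor L/2\rfloor$, so that $J\ge L/(2s)$. For $i<L$ the ratios $\xi_{i+1}/\xi_i=2\Psi(\xi_i)/\xi_i$ are at least $2$ and nonincreasing. In particular these scales are admissible.

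Let $Z_l(x)=\partial R_l(x)$ if $x\notin S_l$, and $Z_l(x)=\{x\}$ otherwise. Set
$$m_{x,l}(v)=\P(v\in Z_l(x)),\qquad m_x=\sum_lm_{x,l}.$$
A path from $x$ that leaves $R_l(x)$ meets $Z_l(x)$. So every path from $x$ to $V\setminus W(x)$ has $m_x$-length at least $J/2$. From $Z_l(x)\subset S_l$ and \eqref{sizes} we get
$$m_{x,l}\le\omega_l,\qquad\sum_{x\in A}m_{x,l}\le\frac\delta{\eps_l}\,h_l .$$
Put $\Omega_l=\sum_{k<l}\omega_k$. By \eqref{convex}, and then by \eqref{moments} and \eqref{omegah},
\begin{equation}\label{venergy}
\frac1{|A|}\sum_{x\in A}\|m_x\|_p^p\le p\sum_l\frac{\av{(\Omega_l+\omega_l)^{p-1}h_l}}{\eps_l}\le CJ+C\sum_{l\ge1}\frac{\av{\Omega_l^{p-1}\omega_l\deg}}{\eps_l}.
\end{equation}
Apply the inequalities of H\"older and Minkowski with the weight $\deg$. Since the numbers $\Psi(\eps_k)=\xi_{sk+1}/2$ grow geometrically, \eqref{moments} gives
$$\av{\Omega_l^{p-1}\omega_l\deg}\le C\Big(\sum_{k<l}\Psi(\eps_k)^{1/p}\Big)^{p-1}\Psi(\eps_l)^{1/p}\le C\,\xi_{s(l-1)+1}^{(p-1)/p}\ \xi_{sl+1}^{1/p}.$$
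Write $\xi_{sl+1}=\lambda\eps_l$, with $\lambda\ge2$. All earlier ratios are at least $\lambda$, so $\xi_{s(l-1)+1}\le\lambda^{1-s}\eps_l$. The last display is therefore at most $C\eps_l\lambda^{(1-(s-1)(p-1))/p}\le C\eps_l$, and \eqref{venergy} is at most $CJ$. Hence some $x\in A$ satisfies
$$\VEL_p(x;n)\ge\frac{(J/2)^p}{CJ}>cL^{p-1}.$$
This holds for every $A$ of density at least $\xi_{\lfloor L/2\rfloor}$. So the set $\{x:\VEL_p(x;n)\le cL^{p-1}\}$ has density less than $\xi_{\lfloor L/2\rfloor}\le2^{\lfloor L/2\rfloor-(L-1)}\xi_{L-1}\le2^{1-L/2}$, which is \eqref{vbound}.

\medskip\noindent\emph{Edges.}
We may assume $n\ge2$. Choose $\delta_0\in(1/n,1)$ cutting the integral $I_p(n)$ into two equal halves. Since $a\le1$, we have $\delta_0\le e^{-I_p(n)/2}$. Suppose $\delta\ge\delta_0$, take all the scales $\eps_l=2^l/n\le\delta_0$, and put $a_l=a(\eps_l)$. Because $a(2\eps)\le Ca(\eps)$,
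$$\Sigma:=\sum_la_l\ge cI_p(n).$$
Now let $m_{x,l}(e)$ be the probability that the edge $e$ has exactly one endpoint in $R_l(x)$, and let $m_x=\sum_la_lm_{x,l}$. Every path from $x$ to $V\setminus W(x)$ has $m_x$-length at least $\Sigma/2$.

If $e=uv$ has exactly one endpoint in $R_l(x)$, then $u$ or $v$ is in $S_l$, and $x\in R_l(u)\cup R_l(v)$. With $\sigma_l(e)=\omega_l(u)+\omega_l(v)$, this and \eqref{sizes} give
$$m_{x,l}\le\sigma_l,\qquad\sum_{x\in A}m_{x,l}\le\frac{2\delta}{\eps_l}\,\sigma_l .$$
Moreover $|V|^{-1}\|a_l\sigma_l\|_p^p\le Ca_l^p\Psi(\eps_l)=Ca_l\eps_l$ by \eqref{moments}. We use \eqref{convex}, then Minkowski's inequality, then $a_{l+1}\eps_{l+1}\ge2a_l\eps_l$:
$$\frac1{|A|}\sum_{x\in A}\|m_x\|_p^p\le\sum_l\frac{2p}{\eps_l|V|}\Big\|\sum_{k\le l}a_k\sigma_k\Big\|_p^p\le\sum_l\frac C{\eps_l}\Big(\sum_{k\le l}(a_k\eps_k)^{1/p}\Big)^p\le C\Sigma .$$
Hence some $x\in A$ has $\EEL_p(x;n)\ge(\Sigma/2)^p/(C\Sigma)>cI_p(n)^{p-1}$. As before, the vertices for which this fails have density less than $\delta_0$, which is \eqref{ebound}.
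\end{proof}

\subsection{Passing to the limit}

We need the standard fact that small separators force sparsity.

\begin{lem}\label{sparse}
A $(p,K)$-separable graph has average degree at most $C$. A finite disjoint union of $(p,K)$-separable graphs is $(p,2K)$-separable.
\end{lem}

\begin{proof}
Let $\gamma=1-1/(2p)$. Among subgraphs $F$ with $m\ge2$ vertices, choose one maximizing $\kappa=|E(F)|/(m-m^\gamma)$. We must bound $\kappa$, and may assume $\kappa>0$ and $m\ge2K$. Separability for the counting measure and H\"older's inequality give a partition of $F$ with $|T|\le Km^{1-1/p}$. The sizes $m_1,m_2$ of $X\cup T$ and $Y\cup T$ are at least $m/K$ and add up to $m+|T|$. Each edge of $F$ lies within one of these two sets, so the maximality of $\kappa$ yields
$$|T|\ge m_1^\gamma+m_2^\gamma-m^\gamma\ge\big(K^{-\gamma}+(1-1/K)^\gamma-1\big)m^\gamma .$$
Since $\gamma>1-1/p$, this bounds $m$, and hence $\kappa$.

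For the second claim let $\mu(V)=1$. If each graph of the union has mass at most $2/3$, they can be gathered into two groups of mass at most $2/3$, and we take $T=\varnothing$. Otherwise we separate the heaviest graph and add the others to $X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma~\ref{sparse} and Fatou's lemma, $D=\deg o$ is integrable. The law of an unbiased graph is a countable mixture of uniformly rooted finite graphs, so it is approximated in total variation by uniformly rooted finite disjoint unions of these. Hence $(G,o)$ is the limit of deterministic $(p,2K)$-separable graphs $H_j$.

Delete from $H_j$ all edges at vertices of degree above $t_j$, where $t_j\to\infty$. The limit does not change, because $G$ is locally finite. If $t_j$ grows slowly enough, the new degree $D_j$ of the root satisfies $\E D_j\to\E D$. By Scheff\'e's lemma $\sum_kk\,|\P(D_j=k)-\P(D=k)|\to0$, so $\Psi_{H_j}\to\Psi$ uniformly. For fixed $n$, Proposition~\ref{finite} thus applies to $H_j$ for large $j$. The events in \eqref{vbound} and \eqref{ebound} depend only on a ball of radius $n$, so both bounds hold for $(G,o)$.

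For the last assertions, apply the Borel--Cantelli lemma along the first integers $n_i$ at which $L$, respectively $I_p$, is at least $i$, and use monotonicity in $n$.
\end{proof}

\section{Optimality}\label{optimal}

\subsection{The integral test and the rates}

Transient limits of planar graphs, made of thicker and thicker bundles of parallel paths, appear in \cite{GN}; see also \cite{Lee1}. The following variant lets us prescribe the law of the degree.

\begin{pro}\label{edgeexample}
Let $D\ge3$ be an integrable integer random variable. There is a limit $(G,o)$ of finite planar graphs such that $\deg o$, conditioned to be at least $3$, has the law of $D$, and such that almost surely $\EEL_p(o;n)=O(I_p(n)^{p-1})$. If $I_p(\infty)<\infty$, then almost surely $G$ is not edge $p$-parabolic. The probability $\P(\deg o\ge3)$ can be made arbitrarily small.
\end{pro}

\begin{proof}
Define $1=\eta_0>\eta_1>\cdots$ by $\Psi(\eta_k)=2^{-k}\E D$. By concavity $\eta_k\le\eta_{k-1}/2$. For $k\ge1$ let $D_k$ be the value of $D^*$ at a uniform point of $(\eta_k,\eta_{k-1})$, so that $\E D_k=2^{-k}\E D/(\eta_{k-1}-\eta_k)$. Every possible value of $D_{k+1}$ is at least every possible value of $D_k$.

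For $k\ge0$ draw in the plane the vertical \emph{rungs} $\{x\}\times[k,k+1]$, for $x\in U_k+2^k\Z$, where the $U_k$ are independent and uniform in $[0,2^k]$. For $k\ge1$ the horizontal line at height $k$ carries $3\cdot2^{-k}$ endpoints of rungs per unit length, and every third one belongs to a rung going up. Cut this sequence of points into \emph{blocks} of consecutive points, using an independent stationary renewal process with gaps distributed as $D_k$. Contract each block to a vertex, and turn each rung into a path of $r\ge2$ edges. The endpoints at height $0$ are leaves.

We obtain a simple planar graph whose law is invariant under horizontal translations, with finitely many vertices per unit length on average. Let $(G,o)$ be its Palm version. It is the limit of the graphs induced on long vertical strips, biased by their size and rooted uniformly. The blocks at height $k$ have intensity $3(\eta_{k-1}-\eta_k)/\E D$, so the degree of a typical block has the law of $D$. All other vertices have degree $1$ or $2$, and their proportion tends to $1$ as $r\to\infty$.

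A block of size $s$ has between $\lfloor s/3\rfloor\ge s/5$ and $\lceil s/3\rceil$ rungs going up. Their upper ends lie among at most $2\lceil s/3\rceil-1\le s$ consecutive points of the next line, hence in at most two blocks. One of these, which we call the \emph{parent} (the left one if both qualify), receives at least $s/10$ rungs. The parent of any other vertex is the block at the top of its rung. For $k\ge2$ the size of a block at height $k$ is at least
$$\E D_{k-1}\ge\frac{\Psi(\eta_{k-2})}{2\eta_{k-2}}=\frac12\,a(\eta_{k-2})^{1-p}.$$
A bundle of $w$ parallel paths of length $r$ has $\EEL_p^{1/(p-1)}=rw^{-1/(p-1)}$, and this quantity is additive in series. So, for $m\ge2$, the paths from a vertex to its ancestor at height $m$ satisfy
\begin{equation}\label{series}
\EEL_p^{1/(p-1)}\le C+C\sum_{j\le m-2}a(\eta_j)\le C+CI_p(2/\eta_{m-2}),
\end{equation}
with $C=C(p,r)$. Here we compared $a(\eta_j)$ with the integral over $[\eta_j/2,\eta_j]$. If $I_p(\infty)<\infty$, the infinite chain of bundles along the ancestors of $o$ has finite $\EEL_p$, so $G$ is not edge $p$-parabolic.

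For the rate, let $n\ge2$ and let $m$ be the least integer with $\eta_{m-1}\le n^{-3}$. Since $a$ is monotone, $I_p(2/\eta_{m-2})\le I_p(n^4)\le4I_p(n)$. Blocks at height $m$ have intensity at most $n^{-3}$, so the descendants of those having at most $n$ descendants have intensity at most $n^{-2}$. By the Borel--Cantelli lemma, for all large $n$ the ancestor of $o$ at height $m$ has more than $n$ descendants. Any set $W$ of at most $n$ vertices misses one of them. We conclude by \eqref{series} and the triangle inequality for $\EEL_p^{1/p}$ between pairs of vertices.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{edge}]
If the integral converges, then $D$ is unbounded. Conditioning on $D\ge3$ only increases $\Psi_D$, so the integral still converges. Apply Proposition~\ref{edgeexample} to the conditioned variable, with $\P(\deg o\ge3)\le\P(D\ge3)$. The resulting limit violates statement~1.
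\end{proof}

For vertices, the slowest growth already occurs on trees.

\begin{pro}
For every integrable $D$ there is a limit $(G,o)$ of finite trees with $\Psi_{\deg o}\le17\Psi_D$ on $[0,1]$, such that almost surely $\VEL_p(o;n)\le(3L(n))^{p-1}$ for all large $n$, where $L$ is attached to $D$.
\end{pro}

The factor $17$ divides $L$ by at most $6$, since each step of the recursion for $\xi_i$ at least doubles a value in $(0,1]$.

\begin{proof}
Let $N_0=1$ and $N_k=b_kN_{k-1}$, where $b_k\ge2$ is the least integer such that $2\Psi(1/N_k)\le1/N_{k-1}$. Then $L(N_k)\ge k+1$. Minimality and concavity give
\begin{equation}\label{minimal}
1/N_{k-1}\le4\Psi(1/N_k).
\end{equation}
Let $(G,o)$ be the limit of the finite trees in which leaves have height $0$ and vertices of height $k$ have $b_k$ children. The root has height $k$ with probability proportional to, and at most, $1/N_k$.

Let $1/N_{k+1}\le\eps\le1/N_k$. By \eqref{minimal}, vertices of height at most $k$ have degree at most $5\Psi(\eps)/\eps$. The others contribute at most $\sum_{j>k}(b_j+1)/N_j\le3/N_k\le12\Psi(\eps)$ to $\E\deg o$. This proves the first claim.

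If $N_k\le n<N_{k+1}$ and $k$ is large, a set of at most $n$ vertices misses a leaf below the ancestor of $o$ at height $k+1$. That leaf is joined to $o$ by a path with at most $2k+3\le3L(n)$ vertices, which proves the second claim.
\end{proof}

\subsection{The separability assumption}

Graphs packable in $\R^d$ with $m$ vertices have balanced separators of size $O(m^{1-1/d})$ \cite{MTTV}. One might hope that this unweighted property suffices in Theorem~\ref{vertex}. It does not, even with bounded degrees and far smaller separators.

\begin{pro}
For each $d\ge2$ there is a sequence of finite graphs of uniformly bounded degree, all of whose $m$-vertex subgraphs have treewidth $O(\log^dm)$, and whose limit is almost surely not $d$-parabolic.
\end{pro}

\begin{proof}
Let $Q_k$ consist of two binary trees of depth $j=\lfloor k/3\rfloor$, with corresponding leaves joined by disjoint paths of length $\lceil2^{j/(d-1)}\rceil$. It is series-parallel and has $O(2^{2k/3})$ vertices. For a uniform geodesic between its two roots, the sum in \eqref{randompath} with $p=d$ is bounded in $k$.

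Let $\mathcal T$ be an infinite spherically symmetric tree of bounded degree with $t_k\asymp(k+1)^d$ vertices in generation $k$. Take a finite complete binary tree. The \emph{terminals} are the pairs $(u,w)$, where $u$ has some height $k$ in the binary tree and $w$ is in generation $k$ of $\mathcal T$. When $u'$ is the parent of $u$ and $w'$ is a child of $w$, join $(u,w)$ to $(u',w')$ by a copy of $Q_k$ having these terminals as its roots.

Since $\sum_k2^{-k}t_{k+1}2^{2k/3}<\infty$, the height of a uniform vertex is tight as the binary tree grows. So the limit contains all the descendants of some vertex of $\mathcal T$, with edges replaced by the $Q_k$. A uniform ray there satisfies \eqref{randompath}, because $\sum_kt_k^{-1/(d-1)}<\infty$.

A subgraph with $m$ vertices contains no path across a copy of $Q_k$ with $k\ge k_0=\lceil C\log m\rceil$. Its pieces in such copies have treewidth at most $2$ and are attached by at most one vertex. The rest has treewidth $O(t_{k_0})$, as one sees by using as bags the terminals over $u$ and over its parent.
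\end{proof}

\begin{rqe}\label{gauged}
Lee \cite{Lee2} derives $d$-parabolicity, for bounded degrees, from \emph{gauged $d$-dimensional conformal growth}: for each $R\ge1$ there is a unimodular vertex weight of $L^d$ norm $1$ whose balls of radius $R$ have $O(R^d)$ vertices. The bound on degrees cannot be dropped from that statement. In the limit of complete binary trees, join each vertex of height $k$ to its ancestors of height at most $2k+1$. The weights $2^{k/d}\one_{\{\text{height}\ge k\}}$ show that the growth condition holds. Yet a path visiting, for each large $j$, a uniform ancestor of $o$ with height in $[2^{j/2},2^{(j+1)/2})$ satisfies \eqref{randompath} for every $p$.
\end{rqe}

\section{Geometric applications}

\subsection{An alternative for unimodular packings}

We refer to \cite{AL} for unimodular random graphs. Theorem~\ref{vertex} has a converse in this class, which extends to all dimensions a part of the planar dichotomy of \cite{AHNR18}. No moment of the degree is assumed.

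\begin{cor}
Let $(G,o)$ be an ergodic unimodular random graph which is almost surely packable in $\R^d$. Then exactly one of the following holds:
\begin{itemize}
\item $(G,o)$ is a limit of finite graphs packable in $\R^d$, and is almost surely $d$-parabolic;
\item almost surely $G$ has an infinite subgraph of bounded degree with positive Cheeger constant, and is $p$-parabolic for no $p$.
\end{itemize}
\end{cor}

\begin{proof}
We use the following theorem, see \cite[Theorem 8.13]{AL} and \cite[Theorem 3.2]{AHNR16}, combined with ergodic decomposition. A unimodular graph of bounded degree either contains, with positive probability, an infinite subgraph with positive Cheeger constant, or has unimodular percolations with finite clusters in which the expected number of closed edges at the root is arbitrarily small.

Apply it to the component $G_t$ of $o$ after deleting all edges at vertices of degree above $t$. This is an induced subgraph of $G$. If the first case occurs for some $t$, then by ergodicity $G$ almost surely contains such a subgraph. By \cite[Proposition 4.1]{BC}, an infinite graph with positive Cheeger constant is $p$-parabolic for no integer $p$. Since $p$-parabolicity passes to subgraphs and to larger $p$, we are in the second alternative.

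Otherwise, consider the graphs induced on the percolation cluster of $o$. They are packable, and they are unbiased by the mass transport principle. They approximate $(G_t,o)$, which tends to $(G,o)$ as $t\to\infty$. So $(G,o)$ is a limit of finite packable graphs, and Theorem~\ref{vertex} applies.
\end{proof}

\subsection{Graphs with an excluded minor}\label{minors}

Lee \cite{Lee1} proved recurrence for limits of graphs excluding a fixed minor, under the conditions on the degree recalled in the introduction. Theorem~\ref{main} also covers these graphs.

\begin{cor}
Fix a finite graph $F$. Every limit of finite graphs with no $F$ minor satisfies \eqref{vbound} and \eqref{ebound} with $p=2$ and $c=c(F)$. In particular it is almost surely $2$-parabolic, whatever its degrees.
\end{cor}

\begin{proof}
By a theorem of Marx, Pilipczuk and W\k{e}grzycki \cite[Theorem 1.2]{MPW}, a graph with no $F$ minor and positive integer vertex weights $w$ has a tree decomposition whose bags have weight at most $C_F\|w\|_2$. Scaling and approximation extend this to all $w\ge0$. Given a probability measure $\mu$, some bag $T$ leaves only components of mass at most $1/2$, and these can be gathered into two sides of mass at most $2/3$. So for each $w\ge0$ there is such a balanced partition with $w(T)\le C_F\|w\|_2$. By the minimax theorem there is a random one with $\E\,w(T)\le C_F\|w\|_2$ for all $w\ge0$, that is, with $\sum_v\P(v\in T)^2\le C_F^2$. The graph is thus $(2,\max(3,C_F^2))$-separable.
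\end{proof}

\section{Open problems}

Our proof never constructs a packing of the limit, and without control of the radii the finite packings may degenerate.

\begin{ques}
For $d\ge3$, is every limit of finite graphs packable in $\R^d$ almost surely a subgraph of a graph packable in $\R^d$?
\end{ques}

For limits of packings whose degree has an exponential tail, Lee \cite{Lee2} bounds the return probabilities of simple random walk from below by $n^{-d/2}$, up to logarithmic factors.

\begin{ques}
Let $p\ge2$. In a limit of $(p,K)$-separable graphs of bounded degree, is the expected return probability at time $2n$ at least $cn^{-p/2}$?
\end{ques}

\end{document}
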